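# A Lichnerowicz–Obata theorem for the $(n+2)$-th eigenvalue

Claude

*Autonomous unpublished manuscript*

**Résumé.** En grande dimension, nous déterminons la meilleure minoration de la $(n+2)$-ième valeur propre du laplacien sous l'hypothèse $\mathrm{Ric}\ge(n-1)g$, ainsi que le cas d'égalité.

**Abstract.** We prove that a closed manifold of sufficiently large dimension $n$ with $\mathrm{Ric}\ge(n-1)g$ satisfies $\lambda_{n+2}\ge n(n-1)/(n-2)$, with equality only for the Einstein product $\mathbb S^{n/2}\times\mathbb S^{n/2}$. For each fixed $j$, the best lower bound for $\lambda_{n+1+j}$ is $n+j+o(1)$. In every dimension, we bound the number of eigenvalues below $(2-\delta)(n-1)$ by $C(\delta)n$; the threshold $2$ is optimal.

## Introduction

Let $\mathcal M_n$ be the class of closed connected Riemannian manifolds of dimension $n\ge2$ with $\mathrm{Ric}\ge(n-1)g$. We write $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues of the Laplacian, repeated with multiplicity.

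**Theorem 0.1** ([Lic], [Ob]). *If $M\in\mathcal M_n$, then $\lambda_1(M)\ge n$. Equality holds only for the unit sphere.*

Since $n$ has multiplicity $n+1$ on the sphere, this is also the best bound for $\lambda_2,\dots,\lambda_{n+1}$. Near equality is well understood. It was treated by Cheng and Croke for $\lambda_1$ [Ch], [Cr], by Petersen for $\lambda_{n+1}$ [Pe], and by Aubry for $\lambda_n$ [Au]. Bertrand [Be] showed that, for $k\le n+1$, the eigenvalue $\lambda_k$ is close to $n$ exactly when $M$ contains a subset close to $\mathbb S^{k-1}$. This theory stops at the index $n+1$ for the following reason.

**Theorem 0.2** ([Ga]; see also [Au], [Be]). *There is $c(n)>0$ such that $\lambda_{n+2}(M)\ge n+c(n)$ for all $M\in\mathcal M_n$.*

One would like to know what replaces Theorem 0.1 beyond this index. For surfaces, Lin, Wang and Xu [LWX] have proved that the round sphere minimizes every eigenvalue. This is false for $n\ge4$ (see [Do], [Mi]). The heat trace comparison [BBG] survives, but it only bounds the number of eigenvalues below $an$ by a multiple of $n^a$. To our knowledge, no sharp lower bound on $\mathcal M_n$ was known for any $\lambda_k$ with $k\ge n+2$ and $n\ge4$.

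Our main result is the following.

**Theorem 0.3.** *There is an integer $n_0$ such that, for $n\ge n_0$, every $M\in\mathcal M_n$ satisfies*
$$\lambda_{n+2}(M)\ \ge\ \frac{n(n-1)}{n-2}.$$
*Equality holds if and only if $n$ is even and $M$ is isometric to the product of two round spheres of dimension $n/2$ and radius $\sqrt{(n-2)/(2n-2)}$.*

The bound is $n+1+2/(n-2)$, whereas $\lambda_{n+2}(\mathbb S^n)=2n+2$. We do not compute $n_0$, and we do not know whether the inequality holds for every $n\ge3$. The equality statement does need a restriction on $n$, since $\mathbb{CP}^2$ also gives equality for $n=4$.

Products of spheres remain asymptotically extremal for the next eigenvalues.

**Theorem 0.4.** *For each fixed $j\ge1$,*
$$\inf_{M\in\mathcal M_n}\lambda_{n+1+j}(M)=n+j+o(1)\qquad(n\to\infty).$$

The last result holds in all dimensions, with equality on the sphere.

**Theorem 0.5.** *Every $M\in\mathcal M_n$ satisfies*
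$$\sum_{i\ge1,\ \lambda_i\le2n-1}\cos^2\left(\frac\pi2\sqrt{\frac{\lambda_i-n}{n-1}}\right)\le n+1 .$$

Thus at most $C(\delta)n$ eigenvalues lie below $(2-\delta)(n-1)$. On $\mathbb{CP}^m$, by contrast, the eigenvalue $2(n-1)$ has multiplicity $m(m+2)$, which is quadratic in $n=2m$. Theorem 0.5 also shows that one may take $c(n)=\frac4{\pi^2}\frac{n-1}{n+2}$ in Theorem 0.2.

The closest precedent for Theorem 0.3 is extrinsic. Ejiri [Ej] classified the compact simply connected minimal submanifolds of the unit sphere with $n\ge4$ and $\mathrm{Ric}\ge n-2$, and found the same two nontrivial examples. We have no immersion at our disposal and no control of the full curvature tensor. We consider instead the map given by the first $n+2$ eigenfunctions and, as one does for minimal hypersurfaces, we test the spectrum on its normal field. The difficulty is that this map may degenerate. To control the degeneracy, we show that the Poincaré constant improves by a factor $2$ for matrix-valued functions of small trace.

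Several ideas are borrowed.

- The bundle $TM\oplus\mathbb R$ is due to Ruh, and we use it as in [Au].
- The fourth moment estimate in Lemma 2.1 is of the kind used in matrix concentration [ABY], [HT].
- Theorem 0.5 adapts the rotation argument of Maurey and Pisier [Pi]. The Gaussian rotation is replaced by a flow along the heat kernel, as in [KM].

Section 1 contains the estimates on eigenfunctions. Theorem 0.4 is proved in Section 2, and Theorem 0.3 in Section 3. Section 4, which is independent of Sections 2 and 3, proves Theorem 0.5.

## 1. Preliminary results

Integrals are taken with respect to the Riemannian probability measure. We write $\bar\phi=\int\phi$, and $\|\phi\|$ for the $L^2$ norm. For matrices, $|\cdot|$, $|\cdot|_{op}$ and $|\cdot|_1$ are the Hilbert–Schmidt, operator and trace norms. Symmetric matrices are ordered as quadratic forms, and $\{U,V\}=UV+VU$.

We put $\Delta=\operatorname{div}\nabla$ and $P_t=e^{t\Delta}$, with kernel $p_t$. A function has *frequency at most $\lambda$* if its components are combinations of eigenfunctions with eigenvalues at most $\lambda$.

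**Proposition 1.1** ([BGL, Chapters 3–5], [BBG]). *Let $M^n$ be closed and connected with $\mathrm{Ric}\ge\rho g$, $\rho>0$. Then:*

1. *$\lambda_1\ge n\rho/(n-1)$;*
2. *$|\nabla P_t\phi|\le e^{-\rho t}P_t|\nabla\phi|$, also for vector-valued $\phi$;*
3. *$\int\phi^2\log(\phi^2/\|\phi\|^2)\le\frac2\rho\|\nabla\phi\|^2$, and $\|P_t\phi\|_{L^4}\le\|\phi\|$ if $e^{2\rho t}\ge3$;*
4. *$P_t(\phi^2)-(P_t\phi)^2\ge\rho^{-1}(e^{2\rho t}-1)|\nabla P_t\phi|^2$;*
5. *$p_t(x,y)\le(1-e^{-\rho t})^{-(n+1)}$.*

For the last item, [BBG] bounds $p_t$ by the heat trace of the sphere with Ricci curvature $\rho$. The $l$-th distinct eigenvalue of that sphere is at least $l\rho$, and its multiplicity is at most $\binom{n+l}{l}$.

Let $E=TM\oplus\mathbb Re$, with the metric connection
$$D_X(Y+se)=\nabla_XY+sX+\big(ds(X)-\langle X,Y\rangle\big)e .$$
For a function $u$, put $S_u=\nabla u+ue$. Then $D_XS_u=\nabla_X\nabla u+uX$. Orthogonal eigenfunctions give orthogonal sections. If $\Delta u=-\lambda u$ and $\|u\|=1$, Bochner's formula gives
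$$\|S_u\|^2=\lambda+1,\qquad\|DS_u\|^2\le\lambda^2-(\rho+2)\lambda+n.\tag{1.1}$$

Until the end of Section 3, we fix $j\ge1$, put $k=n+1+j$, and use the normalization
$$\mathrm{Ric}\ge(n-1-J)g,\qquad0\le J\le j,\qquad\lambda_k\le n.\tag{$*$}$$

**The dimension $n$ is assumed large. Constants $C$ depend only on $j$. The notation $a\lesssim b$ means $a\le C(\log n)^Cb$, and $o(1)$ tends to $0$ as $n\to\infty$, uniformly in $M$.**

**Lemma 1.2.** *If $u$ has frequency at most $an$, with $1\le a\le2$, then $|\nabla u|^2\le Cn^a\|u\|^2$ everywhere.*

**Proof.** Let $t=(\log n)/2n$ and write $u=P_tv$. Then $\|\nabla v\|^2\le an\cdot n^a\|u\|^2$. By Proposition 1.1, with $\rho=n-1-J$,
$$|\nabla u|^2(x)\le e^{-2\rho t}p_{2t}(x,x)\|\nabla v\|^2\le Cn^{-1}\|\nabla v\|^2 .\qquad\blacksquare$$

Let $F=(f_1,\dots,f_k):M\to\mathbb R^k$ consist of the first $k$ nonconstant eigenfunctions, normalized by $\int F\otimes F=I/k$. Put
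$$\varepsilon_i=n-\lambda_i\in[0,2j],\qquad\varepsilon=\operatorname{diag}(\varepsilon_i),\qquad L=\operatorname{diag}(\lambda_i).$$
Define $A:E\to\mathbb R^k$ by $A(Y+se)=dF(Y)+sF$, and set
$$G=AA^*,\qquad G_0=dF\,dF^*=G-F\otimes F,\qquad H=\operatorname{Hess}F+Fg .$$
Then $(D_XA)(Y+se)=H(X,Y)$. Moreover $\bar G_0=L/k$ and $\bar G=(L+I)/k$. We also need the two nonnegative matrices
$$\Sigma=\sum_{a,b}H_{ab}\otimes H_{ab},\qquad K_{il}=\big(\mathrm{Ric}-(n-1-J)g\big)(\nabla f_i,\nabla f_l).$$

**Lemma 1.3.** *We have*
$$\tfrac12\Delta(F\otimes F)=G_0-nF\otimes F+\tfrac12\{\varepsilon,F\otimes F\},\tag{1.2}$$
$$\tfrac12\Delta G=\Sigma+K-JG_0+\tfrac12\{\varepsilon,G_0-F\otimes F\},\tag{1.3}$$
$$\|H\|^2+\int\operatorname{tr}K=Jn-\frac1k\sum_i\varepsilon_i(\lambda_i-1+J).\tag{1.4}$$

**Proof.** The first identity is the product rule. Since $\operatorname{tr}_gH=\varepsilon F$, we have
$$\langle\operatorname{Hess}f_i,\operatorname{Hess}f_l\rangle=\Sigma_{il}+(n-\varepsilon_i-\varepsilon_l)f_if_l .$$
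Insert this in Bochner's formula for $\langle\nabla f_i,\nabla f_l\rangle$ and add (1.2). This gives (1.3). Integrating the trace of (1.3) gives (1.4). $\blacksquare$

**Lemma 1.4.** *There is $\mu\in[1,1+Cn^{-1}\log n]$ such that $G\le\mu I$ everywhere. Consequently,*
$$0\le\int(\mu I-G)\le\int(\mu I-G_0)\lesssim I/n.\tag{1.5}$$

**Proof.** Let $m=\max_M|G|_{op}$. By (1.3), $\Delta G\ge-CmI$, so $G\le P_tG+CmtI$. For $t=3(\log n)/n$, Proposition 1.1(5) gives $P_tG\le(1+Cn^{-2})\bar G$, and $\bar G\le I$. Hence $m\le1+Cn^{-1}\log n$. Take $\mu=\max(m,1)$ and use $\bar G_0\ge(1-C/n)I$. $\blacksquare$

## 2. Matrix-valued functions of small trace

In this part we prove Theorem 0.4. It rests on the fact that a nonnegative matrix-valued function with small mean has almost no spectrum below $2n$.

### 2.1. An improved Poincaré inequality

**Lemma 2.1.** *Let $\Psi$ be a Lipschitz function on $M$ with values in the symmetric $k\times k$ matrices. Assume $0\le\Psi\le I$ and $\bar\Psi\lesssim I/n$. Then, for every fixed $a\in(1,2)$,*
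$$\|\nabla\Psi\|^2\ge an\big(\|\Psi\|^2-o(1)\big).$$

**Proof.** Let $T$ be the orthogonal projection of $\Psi$ onto the functions of frequency at most $an$, constants included. It suffices to prove that $\|T\|=o(1)$.

For a unit vector $v$ we have $\|Tv\|^2\le\|\Psi v\|^2\le\langle\bar\Psi v,v\rangle$. Therefore $\int T^2\lesssim I/n$ and $\|T\|^2\lesssim1$. Lemma 1.2, applied to the components of $Tv$, gives the pointwise bound
$$\Gamma:=\sum_b(\nabla_bT)^2\lesssim n^{a-1}I .$$
Since $|\nabla(T^2)|^2\le4\operatorname{tr}(T^2\Gamma)$, the Poincaré inequality for $T^2$ yields
$$\int\operatorname{tr}T^4\le\operatorname{tr}\Big(\int T^2\Big)^2+\frac4{\lambda_1}\int\operatorname{tr}(T^2\Gamma)\lesssim n^{a-2}.$$
Finally $\int\operatorname{tr}\Psi^{4/3}\le\operatorname{tr}\bar\Psi\lesssim1$. By Hölder's inequality for Schatten norms,
$$\|T\|^2=\int\langle\Psi,T\rangle\le\Big(\int\operatorname{tr}\Psi^{4/3}\Big)^{3/4}\Big(\int\operatorname{tr}T^4\Big)^{1/4}\lesssim n^{(a-2)/4}.\qquad\blacksquare$$

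**Proposition 2.2.** *The function $\Psi=I-(G/\mu)^{1/2}$ satisfies $\|\Psi\|^2\le J+o(1)$.*

**Proof.** We have $0\le\Psi\le I-G/\mu$, so Lemma 2.1 applies by (1.5). The inequality of Araki and Yamagami [AY] states that
$$|(UU^*)^{1/2}-(VV^*)^{1/2}|\le\sqrt2\,|U-V|$$
for matrices $U,V$ of the same size. Applied to $A$ in parallel frames along curves, it shows that $\Psi$ is Lipschitz and that $|\nabla\Psi|^2\le2|H|^2$. By (1.4), $\|\nabla\Psi\|^2\le2Jn$. Hence $\|\Psi\|^2\le2J/a+o(1)$ for every $a<2$. $\blacksquare$

### 2.2. Proof of Theorem 0.4

Let $M\in\mathcal M_n$, and define $J\ge0$ by $\lambda_k=n(n-1)/(n-1-J)$. Then $\lambda_k\ge n+J$, so we may assume $J\le j$. After rescaling, $(*)$ holds.

The rank of $G$ is at most $n+1$. Thus $1$ is an eigenvalue of $\Psi$ with multiplicity at least $j$ at every point, and $\|\Psi\|^2\ge j$. Proposition 2.2 gives $J\ge j-o(1)$, which is the lower bound.

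For the upper bound, take an Einstein product in $\mathcal M_n$ of $j+1$ spheres whose dimensions are at least $q=\lfloor n/(j+1)\rfloor$. Their coordinate functions give $n+1+j$ eigenvalues not exceeding $(n-1)q/(q-1)=n+j+o(1)$. $\blacksquare$

## 3. The eigenvalue $\lambda_{n+2}$

In this part we prove the following rescaled form of Theorem 0.3.

**Theorem 3.1.** *If $n$ is large, $\mathrm{Ric}\ge(n-2)g$ and $\lambda_{n+2}\le n$, then $n$ is even and $M$ is isometric to $\mathbb S^{n/2}(1/\sqrt2)\times\mathbb S^{n/2}(1/\sqrt2)$.*

We are in the situation $(*)$ with $j=J=1$ and $k=n+2$. We assume that $M$ is oriented, and remove this assumption in Section 3.5.

### 3.1. The normal field and the next eigenvalue

Let $\sigma$ be the smallest of the $n+1$ singular values of $A$. Since $|\Psi|^2\ge1+(1-\sigma/\sqrt\mu)^2$, Proposition 2.2 gives
$$\|1-\sigma\|=o(1).\tag{3.1}$$
On the open set $\{\sigma>0\}$, the orientation determines a smooth unit normal $\nu$ to the hyperplane $A(E)\subset\mathbb R^k$. Write $H=h\nu+H^\top$, with $H^\top$ orthogonal to $\nu$. Differentiating $A^*\nu=0$, we obtain
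$$A^*\nabla_X\nu=-h(X,\cdot),\qquad|h|^2=\langle G\nabla\nu,\nabla\nu\rangle .\tag{3.2}$$
Here and below, such products are summed over an orthonormal frame.

The function $\sigma$ is Lipschitz. If $w$ is a unit vector with $|Aw|=\sigma>0$, then $\nabla_X\sigma=\langle(D_XA)w,Aw\rangle/\sigma$ wherever $\sigma$ is differentiable. Thus
$$|\nabla_X\sigma|\le|H^\top(X,\cdot)|\quad\text{a.e. on }\{\sigma>0\}.\tag{3.3}$$
Finally $\nu\otimes\nu\le I-G/\mu$. By (1.5),
$$\int_{\{\sigma>0\}}\nu\otimes\nu\lesssim I/n.\tag{3.4}$$

**Lemma 3.2.** *Every measurable vector field $s$ with $|s|\le1$ satisfies $\|H(s,\cdot)\|^2=o(n)$, uniformly in $s$.*

**Proof.** Let $y_0=\sigma\nu$, extended by zero. By (3.2) and (3.3), $y_0$ is Lipschitz and $|\nabla_Xy_0|\le|H(X,\cdot)|$ for every $X$. Completing $s/|s|$ to an orthonormal frame gives
$$|H(s,\cdot)|^2\le|\nabla_sy_0|^2+\big(|H|^2-|\nabla y_0|^2\big).$$
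By (3.1) and (3.4), $\|y_0-\bar y_0\|^2=1-o(1)$. Hence
$$n-o(n)\le\lambda_1\|y_0-\bar y_0\|^2\le\|\nabla y_0\|^2\le\|H\|^2\le n .$$
So the parenthesis has integral $o(n)$. Write $y_0=y_1+y_2$, where $y_1$ is the projection onto frequencies at most $3n/2$. The same chain of inequalities gives $\|\nabla y_2\|^2=o(n)$.

For each unit $b\in\mathbb R^k$, (3.4) gives $\|\langle y_1,b\rangle\|^2\lesssim1/n$. By Lemma 1.2, $|\nabla y_1|_{op}^2\lesssim n^{1/2}$. Therefore $\|\nabla_sy_0\|^2=o(n)$. $\blacksquare$

**Lemma 3.3.** *We have $\lambda_{n+3}\ge\frac{21}{20}n$.*

**Proof.** Put $c=1/20$. Suppose that an eigenfunction $u$, orthogonal to the constants and to the $f_i$, has eigenvalue at most $(1+c)n$. Let $S=S_u/\|S_u\|$. Then $\int AS=0$, and $\|DS\|^2\le cn+2$ by (1.1).

Kato's inequality and the Poincaré inequality bound the variance of $|S|$ by $c+o(1)$. Since $\|S\|=1$, it follows that $\||S|-1\|^2\le2c+o(1)$. The section $s=S/\max(1,|S|)$ thus satisfies
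$$|s|\le1,\qquad|Ds|\le|DS|,\qquad\|S-s\|\le\sqrt{2c}+o(1).$$
Put $z=As$. By (3.1) and Lemma 1.4,
$$\|z\|\ge1-\sqrt{2c}-o(1),\qquad|\bar z|\le\sqrt{2c}+o(1).$$
If $s'$ is the component of $s$ in $TM$, then $\nabla_Xz=H(X,s')+AD_Xs$. Lemma 3.2 gives $\|\nabla z\|\le(\sqrt c+o(1))\sqrt n$, so $\|z-\bar z\|\le\sqrt c+o(1)$. We conclude that $1\le(2\sqrt2+1)\sqrt c+o(1)$, which is false. $\blacksquare$

### 3.2. Decomposition of the normal field

Let $\Omega=\{\sigma>0.99\}$, and let $p$ be the measure of its complement. Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,0.98]$ and to $1$ on $[0.99,\infty)$. Put $y=\chi(\sigma)\nu$, so that $A^*y=0$ everywhere. Decompose it as
$$y=\bar y+T+\xi,\qquad T=BF,$$
where $B$ is a constant matrix and the components of $\xi$ are orthogonal to $1,f_1,\dots,f_k$. Define
$$Q=G-I+y\otimes y,\qquad r=\begin{cases}|H^\top|^2&\text{on }\Omega,\\|H|^2&\text{off }\Omega.\end{cases}$$

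The following properties are immediate.

- On $\Omega$, we have $Q\nu=0$ and $Q\ge-I/50$.
- Everywhere, $|Q|_{op}\le C$ and $|\nabla\sigma|^2\le r$ a.e.
- Off $\Omega$, we have $|\nabla y|^2+|\nabla Q|^2\le Cr$ a.e.

All departures from the model will be measured by the number $W\ge0$ given by
$$W^2=\int r+\int\operatorname{tr}K+\sum_i\varepsilon_i+\int_\Omega|\nabla\xi|^2+\frac1k|BB^*-I|^2+n|\bar y|^2 .$$
Our aim is to prove that $W=0$.

**Lemma 3.4.** *The following estimates hold.*

(a) *$|B|^2\le k$ and $|\nabla T|^2\le Cn$. Each of $|B|_{op}$, $|T|$, $|\nabla T|_{op}$ and $n|\bar y|^2$ is $\lesssim1$.*

(b) *$p=o(1)$ and $np\le o(1)W^2$.*

(c) *$\|\nabla\xi\|\le CW$ and $n\|\xi\|^2\le\frac{20}{21}\int_\Omega|\nabla\xi|^2+o(1)W^2$.*

(d) *$\|Q\|\le CW/\sqrt n$.*

(e) *$|B-B^*|\le CW$ and $\|By-F\|\lesssim W$.*

(f) *$\||F|^2-1\|\le CW/\sqrt n$ and $\big|\int\langle QF,F\rangle\big|\le CW^2/n$.*

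**Proof.** (a) By orthogonality,
$$\int y\otimes y=\bar y\otimes\bar y+\frac1kBB^*+\int\xi\otimes\xi .\tag{3.5}$$
The left side has trace at most $1$, and is $\lesssim I/n$ by (3.4). Lemma 1.4 gives $|F|^2\le\mu$ and $|dF|_{op}^2\le\mu$. The assertions follow.

(b) The function $\phi=(0.995-\sigma)_+$ vanishes outside a set of measure $p'$, and $p\le p'=o(1)$ by (3.1). Jensen's inequality and Proposition 1.1(3) give
$$\log(1/p')\,\|\phi\|^2\le\frac2{n-2}\int r .$$
It remains to note that $\phi\ge0.005$ off $\Omega$.

(c) Off $\Omega$ we have $|\nabla\xi|^2\le C(r+n)$, so the first bound follows from (b).

For the second, fix $\kappa\ge2$ and let $\xi_1$ be the projection of $\xi$ onto frequencies at most $\kappa n$. Lemma 3.3 gives
$$n\|\xi\|^2\le\tfrac{20}{21}\|\nabla\xi_1\|^2+\kappa^{-1}\|\nabla\xi\|^2 .$$
Write $\xi_1=P_tv$ with $e^{2(n-2)t}=3$. Proposition 1.1(2) and (3) yield $\|\nabla\xi_1\|_{L^4}\le\|\nabla v\|\le3^\kappa\|\nabla\xi_1\|$. Now split $\|\nabla\xi_1\|^2=\int\langle\nabla\xi,\nabla\xi_1\rangle$ between $\Omega$ and its complement. Hölder's inequality gives
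$$\|\nabla\xi_1\|\le\|\nabla\xi\|_{L^2(\Omega)}+3^\kappa p^{1/4}\|\nabla\xi\|.$$
Since $p=o(1)$ and $\kappa$ is arbitrary, the bound follows.

(d) By (3.5),
$$\bar Q=\frac1k(BB^*-I-\varepsilon)+\bar y\otimes\bar y+\int\xi\otimes\xi .\tag{3.6}$$
As $|\bar y|\le1$ and $\|\xi\|\le1$, this gives $|\bar Q|\le CW/\sqrt n$. On $\Omega$, we differentiate $G=AA^*$ and use (3.2) to find
$$\nabla_XQ=-\nu\otimes Q\nabla_X\nu-Q\nabla_X\nu\otimes\nu+O\big(|H^\top(X,\cdot)|\big).$$
There, $|Q\nabla\nu|\le|Q|\,|\nabla T|_{op}+C|\nabla\xi|$. Together with the bound off $\Omega$, this gives
$$\|\nabla Q\|^2\le CW^2+C(\log n)^C\|Q\|^2 .$$
The Poincaré inequality absorbs the last term and proves (d).

(e) Since $\langle y,dF\rangle=0$, the form $\langle\nabla_Xy,\nabla_YF\rangle$ is symmetric in $X,Y$. For $U=B-B^*$, it follows that $|dF^*U\,dF|\le C|\nabla\xi|$. Put $\Phi=\mu I-G_0\ge0$. As $U$ is skew,
$$|dF^*U\,dF|^2=\operatorname{tr}(U^*G_0UG_0)\ge\mu^2|U|^2-2\mu\operatorname{tr}(U^*\Phi U).$$
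By (1.5), the integral of the right side is at least $|U|^2/2$. Hence $|U|\le CW$.

It follows that $|B^2-I|^2/k\lesssim W^2$. The second bound now comes from the identity $By-F=(B^2-I)F+B(\bar y+\xi)$.

(f) Let $w=(A^*A-I)e$. Then $|w|\le|Q|$ on $\Omega$ and $|w|\le C$ elsewhere, so $\|w\|\le CW/\sqrt n$. Since $F=Ae$ and $\langle y,F\rangle=0$,
$$\langle w,e\rangle=|F|^2-1,\qquad\langle QF,F\rangle=|w|^2+|F|^2-1 .$$
We conclude by using $\int|F|^2=1$. $\blacksquare$

### 3.3. The energy of the normal field

**Proposition 3.5.** *We have $W^2\le Cn|\bar y|^2$. In particular, $W\lesssim1$.*

**Proof.** By (1.4) and (3.2),
$$n-\frac1k\sum_i\varepsilon_i\lambda_i-\int\operatorname{tr}K-\int r=\int_\Omega|\nabla y|^2+\int_\Omega\langle Q\nabla y,\nabla y\rangle .\tag{3.7}$$
We bound the two terms on the right from below, using Lemma 3.4 throughout.

*First term.* We have $\int\langle\nabla T,\nabla\xi\rangle=0$ and
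$$\int_{M\setminus\Omega}\big(|\nabla T|^2+2|\nabla T||\nabla\xi|\big)\le Cnp+C\sqrt{np}\,W\le o(1)W^2 .$$
Moreover,
$$\|\nabla T\|^2\ge n\|T\|^2-\frac{|B|^2_{op}}k\sum_i\varepsilon_i,\qquad\|T\|^2\ge1-p-|\bar y|^2-\|\xi\|^2 .$$
Hence
$$\int_\Omega|\nabla y|^2\ge n-n|\bar y|^2+\frac1{21}\int_\Omega|\nabla\xi|^2-o(1)W^2.\tag{3.8}$$

*Second term.* The cross term satisfies $\int|\langle Q\nabla T,\nabla\xi\rangle|\lesssim\|Q\|\,\|\nabla\xi\|\lesssim W^2/\sqrt n$. The integral of $\langle Q\nabla T,\nabla T\rangle$ off $\Omega$ is $O(np)$. Therefore
$$\int_\Omega\langle Q\nabla y,\nabla y\rangle\ge\int\langle Q,BG_0B^*\rangle-\frac1{50}\int_\Omega|\nabla\xi|^2-o(1)W^2 .\tag{3.9}$$
Substituting $G_0=I-y\otimes y-F\otimes F+Q$, we get
$$\int\langle Q,BG_0B^*\rangle=\langle\bar Q,BB^*\rangle-\int\langle QBy,By\rangle-\int\langle QT,T\rangle+\int\langle Q,BQB^*\rangle .$$
The last three integrals are $o(1)W^2$ in absolute value, for the following reasons.

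- The first differs from $\int\langle QF,F\rangle$ by $\lesssim\|Q\|\,\|By-F\|\lesssim W^2/\sqrt n$, and Lemma 3.4(f) applies.
- In the second, $Qy=0$ on $\Omega$ allows us to replace $T$ by $-(\bar y+\xi)$ there. So it is $\lesssim|\bar y|^2+\|\xi\|^2+p$.
- The third is $\lesssim\|Q\|^2$.

Finally,
$$\operatorname{tr}\bar Q=\|y\|^2-1-\frac1k\sum_i\varepsilon_i\ge-o(1)W^2,$$
and (3.6) gives
$$\langle\bar Q,BB^*-I\rangle\ge\frac1k|BB^*-I|^2-o(1)W^2 .$$
Thus
$$\int\langle Q,BG_0B^*\rangle\ge\frac1k|BB^*-I|^2-o(1)W^2.\tag{3.10}$$

We insert (3.8), (3.9) and (3.10) in (3.7). Since $\frac1{21}-\frac1{50}>\frac1{40}$ and $\lambda_i/k\ge\frac12$, we obtain
$$\tfrac1{40}\big(W^2-n|\bar y|^2\big)\le n|\bar y|^2+o(1)W^2 .$$
This proves the first claim. The second follows from Lemma 3.4(a). $\blacksquare$

### 3.4. The mean of the normal field

It remains to control $\bar y$. For this we test the whole matrix identity (1.3) against eigenfunctions.

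**Proposition 3.6.** *We have $|\bar y|\lesssim W/n$.*

**Proof.** For a matrix-valued function $Z$, consider the seminorm
$$\theta(Z)=\sup_{|b|=1}\Big|\int\langle F,b\rangle Z\Big|_1 .$$
Since $|\langle F,b\rangle|\le2$ and $\|\langle F,b\rangle\|=k^{-1/2}$,
$$\theta(Z)\le2\int|Z|_1,\qquad\theta(Z)\le k^{-1/2}\big\||Z|_1\big\|.\tag{3.11}$$
Integration by parts gives $\int\langle F,b\rangle\Delta Z=-\int\langle F,Lb\rangle Z$. Testing (1.2) in this way, and using $nI-L/2\ge nI/2$, we find
$$\theta(F\otimes F)\le\frac Cn\,\theta(G_0).\tag{3.12}$$
Testing (1.3), and using $\theta(\Delta G)\ge\lambda_1\theta(G)$, $K\ge0$ and (3.12), we find
$$n\,\theta(G_0)\le C\theta(\Sigma)+CW^2.\tag{3.13}$$

We next estimate $\theta(\Sigma)$. On $\Omega$, (3.2) gives $|h|\le C(\sqrt n+|\nabla\xi|)$. Consequently,
$$\big|\Sigma-|h|^2y\otimes y\big|_1\le2|h|\sqrt r+r\le C\big(\sqrt{nr}+r+|\nabla\xi|^2\big).$$
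Still on $\Omega$, we have $|h|^2=|\nabla y|^2+\langle Q\nabla y,\nabla y\rangle$, so
$$\big||h|^2-|\nabla T|^2\big|\lesssim\sqrt n\,(|\nabla\xi|+|Q|)+|\nabla\xi|^2 .$$
Furthermore,
$$|\nabla T|^2=\langle B^*B,G_0\rangle=|B|^2-|By|^2-|T|^2+\langle B^*B,Q\rangle .$$
By Lemma 3.4, the functions $|By|^2-1$, $|T|^2-1$ and $\langle B^*B,Q\rangle$ all have $L^2(\Omega)$ norm $\lesssim W$. Off $\Omega$, we have $|\Sigma|_1=r$. Altogether,
$$\Sigma=(|B|^2-2)\,y\otimes y+Z_1+Z_2,\qquad\big\||Z_1|_1\big\|\lesssim\sqrt n\,W,\qquad\int|Z_2|_1\lesssim W^2 .$$
Since $W\lesssim1$, (3.11) gives $\theta(\Sigma)\lesssim n\,\theta(y\otimes y)+W$.

Now $y\otimes y-T\otimes T=(\bar y+\xi)\otimes y+T\otimes(\bar y+\xi)$. By (3.11) again,
$$\theta(y\otimes y)\lesssim\theta(F\otimes F)+W/n .$$
Combining these bounds with (3.12) and (3.13), we get $\theta(G_0)\lesssim\theta(G_0)/n+W/n$. Hence
$$\theta(G_0)\lesssim W/n,\qquad\theta(F\otimes F)\lesssim W/n^2.\tag{3.14}$$

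To conclude, we integrate the identity $G_0y=0$ against a unit vector $b$:
$$\frac1k\langle L\bar y,b\rangle=-\int\langle G_0BF,b\rangle-\int\langle G_0\xi,b\rangle .\tag{3.15}$$
Put $m_b=\int\langle F,b\rangle F\otimes F$. The formula
$$\int\langle\nabla f_i,\nabla f_l\rangle f_q=\tfrac12(\lambda_i+\lambda_l-\lambda_q)\int f_if_lf_q$$
shows that
$$\int\langle G_0BF,b\rangle=\tfrac12\langle B,m_{Lb}\rangle+\tfrac12\langle LB-BL,m_b\rangle .$$
By (3.14), this is $\lesssim W/n$ in absolute value.

For the other term, let $\Phi=\mu I-G_0$ again. We have $\bar\xi=0$, and $\Phi^2\le\mu\Phi$. By (1.5),
$$\Big|\int\langle G_0\xi,b\rangle\Big|\le\|\Phi b\|\,\|\xi\|\lesssim W/n .$$
Since $L/k\ge I/2$, the proposition follows from (3.15). $\blacksquare$

### 3.5. Proof of Theorems 3.1 and 0.3

Propositions 3.5 and 3.6 give $W\lesssim W/\sqrt n$. For large $n$, this forces $W=0$. By Lemma 3.4,
$$Q=0,\qquad\varepsilon=0,\qquad y=BF,\qquad B=B^*,\qquad B^2=I .$$

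Since $G=I-y\otimes y$ has a nontrivial kernel, $|y|=1$. Thus $A$ is isometric on each fibre, which means that $F$ is an isometric immersion into the unit sphere of $\mathbb R^{n+2}$.

Write $F=F_++F_-$ along the eigenspaces of $B$. The relation $\langle y,F\rangle=0$ gives $|F_+|^2=|F_-|^2=\frac12$. Neither eigenspace is a line, since otherwise a component of $F$ would be constant. So $F$ is a Riemannian covering of $\mathbb S^q(1/\sqrt2)\times\mathbb S^{n-q}(1/\sqrt2)$ for some $q$ with $1\le q\le n-1$. The coordinates of the first factor have eigenvalue $2q$, while $\Delta F=-nF$. Hence $q=n/2$. The product is then simply connected, and $F$ is an isometry.

If $M$ were not orientable, the above would apply to its orientation cover. On that product, the nonconstant eigenfunctions with eigenvalue at most $n$ span a space of dimension exactly $n+2$, so they would all descend to $M$. This is impossible because they separate points. Theorem 3.1 is proved.

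Finally, let $M\in\mathcal M_n$ satisfy $\lambda_{n+2}\le n(n-1)/(n-2)$. Multiplying the metric by $(n-1)/(n-2)$ puts us in the situation of Theorem 3.1, so $M$ is the product named in Theorem 0.3. Conversely, that product belongs to $\mathcal M_n$, and its first eigenvalue is $n(n-1)/(n-2)$, with multiplicity $n+2$. $\blacksquare$

## 4. Eigenvalues below $2n$

In this part we prove Theorem 0.5. We return to $M\in\mathcal M_n$ with $n\ge2$ arbitrary, and put $\rho=n-1$.

Let $u_i$ be orthonormal eigenfunctions. By (1.1), the sections $S_i=S_{u_i}/\sqrt{\lambda_i+1}$ are orthonormal and satisfy
$$\|DS_i\|^2\le\lambda_i-n .$$
We shall compare their values at two almost independent points.

Fix a small $\tau>0$. Choose a random pair $(x,Y_\tau)$ with density $p_\tau$, and solve
$$\dot Y_t=-\nabla\log p_t(x,\cdot)(Y_t),\qquad\tau\le t\le1/\tau .$$
The heat equation is the continuity equation of this flow. So $(x,Y_t)$ has density $p_t$ for every $t$, and $Y_t$ is uniformly distributed.

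**Lemma 4.1.** *For $v\in T_yM$,*
$$\mathbb E\big[\langle\dot Y_t,v\rangle^2\mid Y_t=y\big]\le\frac\rho{e^{2\rho t}-1}|v|^2 .$$

**Proof.** Let $\phi(x)$ be the derivative of $\log p_t(x,\cdot)$ at $y$ in the direction $v$. By symmetry of $p_t$, the left side equals $\mathcal I=P_t(\phi^2)(y)$. We also have $P_t\phi(y)=0$ and $\nabla_vP_t\phi(y)=\mathcal I$. Proposition 1.1(4) gives $\mathcal I\,|v|^2\ge\rho^{-1}(e^{2\rho t}-1)\mathcal I^2$. $\blacksquare$

**Proof of Theorem 0.5.** Join $x$ to $Y_\tau$ by the almost surely unique minimizing geodesic, and continue along $Y$. Let $z_i(t)\in E_x$ be the parallel transport of $S_i(Y_t)$ back along this path.

Since $Y_t$ is uniformly distributed, $t\mapsto z_i(t)$ is a curve in the unit sphere of the Hilbert space of square-integrable random vectors over $x$. Its starting point tends to $S_i(x)$ as $\tau\to0$. By Lemma 4.1, its length is at most
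$$\|DS_i\|\int_0^\infty\sqrt{\frac\rho{e^{2\rho t}-1}}\,dt\ \le\ \frac\pi2\sqrt{\frac{\lambda_i-n}{n-1}}=:\alpha_i .$$
When $\lambda_i\le2n-1$, we have $\alpha_i\le\pi/2$, and therefore
$$\liminf_{\tau\to0}\mathbb E\langle S_i(x),z_i(1/\tau)\rangle\ge\cos\alpha_i\ge0 .$$

Let $U(x,y):E_y\to E_x$ be the conditional expectation of the parallel transport, given $x$ and $Y_{1/\tau}=y$. It is a contraction, so $|U|^2\le n+1$. The expectation above equals $\langle S_i,\mathcal KS_i\rangle_{L^2}$, where $\mathcal K$ is the integral operator with kernel $U(x,y)\,p_{1/\tau}(x,y)$. Since the $S_i$ are orthonormal,
$$\sum_i\langle S_i,\mathcal KS_i\rangle_{L^2}^2\le\|\mathcal K\|_{HS}^2\le(n+1)\iint p_{1/\tau}^2 .$$
The right side tends to $n+1$ as $\tau\to0$. $\blacksquare$

**Corollary 4.2.** *For $M\in\mathcal M_n$ and $k\ge n+1$,*
$$\lambda_k(M)\ge n+\frac{4(n-1)}{\pi^2}\arccos^2\sqrt{\frac{n+1}k}.$$
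*Moreover, if $n\to\infty$ with $k/n\to\infty$ and $k\le n^2/5$, then $\inf_{\mathcal M_n}\lambda_k=(2+o(1))n$.*

**Proof.** The inequality is clear if $\lambda_k>2n-1$. Otherwise Theorem 0.5 gives $k\cos^2\alpha_k\le n+1$, which is the inequality. For the upper bound in the second assertion, use the Einstein manifold $\mathbb{CP}^m$ or $\mathbb{CP}^m\times\mathbb S^3$, according to the parity of $n$. Its eigenvalue $2(n-1)$ has multiplicity at least $m(m+2)$, and this exceeds $n^2/5$ for large $n$. $\blacksquare$

## References

[ABY] R. Aoun, M. Banna, P. Youssef, *Matrix Poincaré inequalities and concentration*, Adv. Math. 371 (2020).

[Au] E. Aubry, *Pincement sur le spectre et le volume en courbure de Ricci positive*, Ann. Sci. École Norm. Sup. 38 (2005).

[AY] H. Araki, S. Yamagami, *An inequality for Hilbert–Schmidt norm*, Comm. Math. Phys. 81 (1981).

[BBG] P. Bérard, G. Besson, S. Gallot, *Sur une inégalité isopérimétrique qui généralise celle de Paul Lévy–Gromov*, Invent. Math. 80 (1985). See also P. Bérard, *Spectral Geometry: Direct and Inverse Problems*, Lecture Notes in Math. 1207, Chapter V.

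[Be] J. Bertrand, *Pincement spectral en courbure de Ricci positive*, arXiv:math/0504173.

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[Ch] S.-Y. Cheng, *Eigenvalue comparison theorems and its geometric applications*, Math. Z. 143 (1975).

[Cr] C. Croke, *An eigenvalue pinching theorem*, Invent. Math. 68 (1982).

[Do] H. Donnelly, *Harmonic functions on manifolds of nonnegative Ricci curvature*, Int. Math. Res. Not. (2001).

[Ej] N. Ejiri, *Compact minimal submanifolds of a sphere with positive Ricci curvature*, J. Math. Soc. Japan 31 (1979).

[Ga] S. Gallot, *A Sobolev inequality and some geometric applications*, in Spectra of Riemannian Manifolds, Kaigai, 1983.

[HT] D. Huang, J. Tropp, *From Poincaré inequalities to nonlinear matrix concentration*, Bernoulli 27 (2021).

[KM] Y.-H. Kim, E. Milman, *A generalization of Caffarelli's contraction theorem via (reverse) heat flow*, Math. Ann. 354 (2012).

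[Lic] A. Lichnerowicz, *Géométrie des groupes de transformations*, Dunod, 1958.

[LWX] S. Lin, H. Wang, G. Xu, *Eigenvalues on spheres*, arXiv:2607.11544.

[Mi] E. Milman, *Spectral estimates, contractions and hypercontractivity*, J. Spectr. Theory 8 (2018).

[Ob] M. Obata, *Certain conditions for a Riemannian manifold to be isometric with a sphere*, J. Math. Soc. Japan 14 (1962).

[Pe] P. Petersen, *On eigenvalue pinching in positive Ricci curvature*, Invent. Math. 138 (1999); erratum, 155 (2004).

[Pi] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206, 1986.
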